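\documentclass[reqno,11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\e}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\MI}{\mathrm{I}}
\newcommand{\dashto}{\dashrightarrow}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\law}{law}
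\DeclareMathOperator{\val}{val}

\title{Hypergraph limits: quotients and polynomial bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Elek and Szegedy showed that a sequence of $k$-uniform hypergraphs with convergent homomorphism densities has a limit hypergraphon. Zhao reproved this with weak regularity partitions. He asked for a simple distance that induces the same topology, and conjectured that his partitionable convergence is equivalent to convergence of densities.

In this paper, we answer the question and prove the conjecture. Our distance compares the quotients of two hypergraphons. It is bounded above and below by powers of the statistical distance between their random samples. The exponent in the upper bound, $2^{-k-2}$, is optimal up to a factor of $32$. For graphs, we improve the bound in the inverse counting lemma from logarithmic to polynomial.
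\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Lov\'asz and Szegedy~\cite{LS06} proved that every convergent sequence of dense graphs has a limit graphon. Much of the strength of their theorem comes from the fact that the convergence is structural. Borgs, Chayes, Lov\'asz, S\'os and Vesztergombi showed that it is equivalent to convergence in the cut metric~\cite{BCLSV08}, and to convergence of the sets of quotients by vertex partitions~\cite{BCLSV12}. See \cite{L12} for the theory.

Limits of hypergraphs were constructed by Elek and Szegedy~\cite{ES12} with ultraproducts, and again by Zhao~\cite{Z15} with a weak regularity lemma. They also arise from the Aldous--Hoover theorem on exchangeable arrays (see \cite{Aus08}). For hypergraphs, however, the natural cut norm does not give a compact space. Zhao asked for a simple and useful distance that agrees with the topology of homomorphism densities, and he ended his paper with a conjecture on the structure of convergent sequences. We settle both problems and make the limit theorem quantitative.

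\subsection{Convergence and limit object}
Fix $k\ge2$. Following \cite{Z15}, let $r(A)$ be the family of nonempty subsets of $A$, let $r_<(A)=r(A)\setminus\{A\}$, and let $r(A,j)$ consist of the members of $r(A)$ of size at most $j$. We write $r[k]$ for $r([k])$, and so on. A function or set on $[0,1]^{r[k]}$ or $[0,1]^{r_<[k]}$ is \emph{symmetric} if it is invariant under the permutations of $[k]$. A \emph{hypergraphon} is a symmetric measurable function $W\colon[0,1]^{r_<[k]}\to[0,1]$.

Throughout, $X=(X_A)_{A\in r(\mathbb N,k)}$ is a family of independent uniform variables in $[0,1]$. Call a $k$-set $e$ an edge if $X_e\le W(X_{r_<(e)})$. The edges inside $[n]$ form the random hypergraph $\GG(n,W)$. For a $k$-uniform hypergraph $F$ on $[n]$, the homomorphism density $t(F,W)$ is the probability that $F\subseteq\GG(n,W)$.

A finite hypergraph $H$ is identified with a hypergraphon $W^H$. Divide $[0,1]$ into equal intervals, one for each vertex, and let $W^H$ indicate whether the intervals containing $x_1,\dots,x_k$ form an edge. A sequence $H_1,H_2,\dots$ is \emph{convergent} if $t(F,H_n)$ converges for every $F$.

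\begin{theorem}[{\cite{ES12}, \cite[Thms.~1.5 and 1.7]{Z15}}]\label{thm:old}
For every convergent sequence $H_1,H_2,\dots$ there is a hypergraphon $W$ with $t(F,H_n)\to t(F,W)$ for all $F$. Every sequence of hypergraphons has a subsequence that converges in this sense to a hypergraphon.
\end{theorem}

To measure the speed of convergence, let $\tau_n(U,W)$ be the total variation distance between the laws of $\GG(n,U)$ and $\GG(n,W)$, and define the \emph{sampling distance}
\[
d(U,W):=\sup_{n\ge1}\frac{\tau_n(U,W)}{n}.
\]
By inclusion--exclusion, $d(W_n,W)\to0$ if and only if $t(F,W_n)\to t(F,W)$ for all $F$.

\subsection{The quotient distance}
Let $\cQ=(Q_1,\dots,Q_q)$ be a partition of $[0,1]^{r[k-1]}$ into symmetric, possibly empty, parts. It gives each $(k-1)$-set $f$ a color, namely the index of the part containing $X_{r(f)}$. The \emph{quotient} $W/\cQ$ is the joint law of the colors of the $k$ faces of $[k]$ and the indicator that $[k]$ is an edge. It is a probability distribution on $[q]^k\times\{0,1\}$. Equivalently, it lists the volume of each cell cut out by $\cQ$ and the average of $W$ on that cell, which is how quotients are defined in \cite{Z15}.

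\begin{definition}
Let $\cS_b(W)$ be the set of quotients of $W$ by symmetric partitions into $2^b$ parts. Let $\rho_b(U,W)$ be the Hausdorff distance between $\cS_b(U)$ and $\cS_b(W)$ with respect to total variation. The \emph{quotient distance} is
\[
\delta(U,W):=\sup_{b\ge1}\frac{\rho_b(U,W)}{b}.
\]
\end{definition}

This is clearly a pseudometric. It involves only edge densities across partitions, and no subhypergraph counts. Here is our main result.

\begin{theorem}\label{thm:main}
For every $k\ge2$ there is a constant $C$ such that all $k$-uniform hypergraphons $U$ and $W$ satisfy
\[
C^{-1}\,d(U,W)^{6k2^k}\le\delta(U,W)\le C\,d(U,W)^{2^{-k-2}}.
\]
\end{theorem}

Together with Theorem~\ref{thm:old}, it gives the following structural form of that theorem.

\begin{corollary}
A sequence $H_1,H_2,\dots$ is convergent if and only if it is Cauchy with respect to $\delta$. In that case $\delta(H_n,W)\to0$ for every limit $W$. After identifying points at distance zero, the hypergraphons form a compact metric space under $\delta$.
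\end{corollary}

The exponential dependence on $k$ in the upper bound is necessary.

\begin{theorem}\label{thm:sharp}
For $k\ge3$, the upper bound in Theorem~\ref{thm:main} is false, for every $C$, if the exponent $2^{-k-2}$ is replaced by any number larger than $2^{-k+3}$.
\end{theorem}

We do not know the best exponent in the lower bound; see Question~\ref{q}.

\subsection{Three consequences of the method}
Zhao proved Theorem~\ref{thm:old} through \emph{partitionable convergence}, a recursive notion that we recall in \S\ref{sec:branch}. He showed that it implies convergence of densities (\emph{left-convergence}) and conjectured the converse \cite[Conj.~6.9]{Z15}.

\begin{theorem}\label{thm:conj}
A sequence of branching partitions left-converges to a branching partition $\wt\sP$ if and only if it partitionably converges to $\wt\sP$.
\end{theorem}

For graphons, the inverse counting lemma of \cite{BCLSV08}, in the form \cite[Lem.~10.32]{L12}, says that if $|t(F,U)-t(F,W)|\le2^{-n^2}$ for all graphs $F$ on $n$ vertices, then the cut distance $\delta_\square(U,W)$ is at most $50/\sqrt{\log n}$. We improve this exponentially.

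\begin{theorem}\label{thm:graph}
All graphons satisfy $\delta_\square(U,W)=O(\tau_n(U,W)^{1/4}+n^{-1/80})$. In particular, if $|t(F,U)-t(F,W)|\le2^{-n^2}$ for all graphs $F$ on $n$ vertices, then $\delta_\square(U,W)=O(n^{-1/80})$.
\end{theorem}

We also find the optimal rate at which finite hypergraphs approximate their limits.

\begin{theorem}\label{thm:sample}
With probability $1-o(1)$, uniformly in $W$, we have $\delta(W,\GG(n,W))=O(1/\log n)$. If $W\equiv1/2$, then $\delta(W,H)=\Omega(1/\log n)$ for every $n$-vertex hypergraph $H$.
\end{theorem}

\subsection{Earlier work}
Our main tool, Theorem~\ref{thm:transfer}, moves a coloring from one hypergraphon to another with similar samples. Statements of this kind go back to Lov\'asz and Vesztergombi~\cite{LV13}, in their work on nondeterministic testing of graphs. For hypergraphs, Elek and Szegedy~\cite{ES12} related convergence to regularity partitions without bounds, and Joos, Kim, K\"uhn and Osthus~\cite{JKKO} showed that sampling preserves such partitions. The closest quantitative result we know is due to Karpinski and Mark\'o~\cite{KM15}, who bounded the sample complexity of nondeterministically testable parameters by a tower of height $4(k-1)+1$. Our bounds are polynomial.

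Carenini and Seth~\cite{CS26} recently showed that, for graphs, testing implies distance estimation with polynomial loss. Corollary~\ref{cor:test} gives a statement of this kind for every $k$. Another notion of hypergraph convergence based on Hausdorff distances was introduced by Zucal~\cite{Zuc23}.

Our proofs rely on conditioning on a few variables to remove correlations, an idea from Montanari~\cite{Mon08} and Raghavendra and Tan~\cite{RT12}. Brand\~ao and Harrow~\cite{BH17} used it for finite de Finetti theorems. The use of entropy as a regularity potential, and of links to sampled vertices as labels, comes from Tao~\cite{T06,T07} and Austin~\cite{Aus08}. The example for Theorem~\ref{thm:sharp} is modeled on the recursive encodings of Arora and Safra~\cite{AS98}.

\subsection{Organization}
We sketch the argument in \S\ref{sec:sketch} and fix notation in \S\ref{sec:notation}. The upper and lower bounds of Theorem~\ref{thm:main} are proved in \S\ref{sec:transfer} and \S\ref{sec:count}. Theorems~\ref{thm:conj} and~\ref{thm:graph} are proved in \S\ref{sec:branch}, Theorem~\ref{thm:sample} in \S\ref{sec:sample}, and Theorem~\ref{thm:sharp} in \S\ref{sec:sharp}.

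\section{Graphs and 3-uniform hypergraphs}\label{sec:sketch}

This section is informal. Let $U$ and $W$ be graphons whose $n$-vertex samples can be coupled to agree. A partition of $U$ colors the vertices of the common sample. Seen from $W$, each vertex has a position and a color, but the color may depend on the positions of all the other vertices. Now reveal, or \emph{pin}, a few vertices. As long as the remaining colors are correlated, pinning lowers the conditional entropy of a color. So with $b$-bit colors we can stop after $O(b)$ steps, at which point each color is nearly a random function of its own position. This function is the partition of $W$ that we want.

For $3$-uniform hypergraphs the colors sit on pairs. Pinning $O(b)$ vertices decorrelates them, but every other vertex must remember the colors of the pairs joining it to the pinned vertices. This is a vertex label with $O(b^2)$ bits, which has to be decorrelated in turn. So the label length is squared at each level, whereas iterating the weak regularity lemma exponentiates it. The squaring is the source of the exponent $2^k$.

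In the other direction, a quotient does not show whether its partition is regular. We therefore choose labels for $U$ that nearly minimize a penalized entropy. This quantity can be read from the quotient, so the matching labels for $W$ nearly minimize it too. Pinning cannot improve either labeling, so both are regular, and they predict the same samples.

\section{Notation}\label{sec:notation}

All sets and functions are measurable, and logarithms have base $2$. Implicit constants depend only on $k$. We often use that $|r([m],k)|\le m^k$.

\subsection{Labelings}
A \emph{labeling} $\phi$ consists of symmetric functions $\phi_j\colon[0,1]^{r[j]}\to\Sigma_j$ for $1\le j\le k$, where the \emph{label sets} $\Sigma_j$ are finite. It \emph{has $b$ bits} if $|\Sigma_j|\le2^b$ for all $j$. It gives each $A\in r(\mathbb N,k)$ the random label $\phi_A:=\phi_{|A|}(X_{r(A)})$.

For any family $Y$ indexed by sets, $Y[M]$ denotes its restriction to the subsets of $M$, and $Y[m]:=Y[[m]]$. For labelings with the same label sets, put
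\[
\tau_m(\phi,\phi'):=\TV\bigl(\law(\phi[m]),\law(\phi'[m])\bigr).
\]
This is nondecreasing in $m$. A pair $(\phi,\psi)$ of labelings is a labeling with product label sets. We regard a hypergraphon as the labeling whose level $k$ is the edge indicator and whose other levels are constant, and we treat symmetric partitions likewise. Thus $W/\cQ$ is the law of $(W,\cQ)[k]$.

A \emph{randomized labeling} is defined in the same way, with each $X_A$ replaced by $(X_A,\xi_A)$, where the $\xi_A$ are further independent uniform variables.

\begin{lemma}\label{lem:derand}
Let $\phi$ be a labeling and $\psi$ a randomized labeling. For all $m$ and $\e>0$ there is a labeling $\psi'$ with $\tau_m((\phi,\psi),(\phi,\psi'))\le\e$.
\end{lemma}

\begin{proof}
Replace each label by its most likely value given $\xi$ and the first $N$ binary digits of the $X_A$, breaking ties by a fixed order. The results $\bar\phi$ and $\bar\psi$ are symmetric, and $\bar\phi$ does not depend on $\xi$. By martingale convergence they tend to $\phi$ and $\psi$ in probability as $N\to\infty$. Define $\psi'$ from $\bar\psi$ by using the remaining digits of $X_A$ in place of $\xi_A$. Then $(\bar\phi,\psi')[m]$ and $(\bar\phi,\bar\psi)[m]$ have the same law. Take $N$ large.
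\end{proof}

\subsection{Entropy}
We write $\Ent$ for entropy and $\MI$ for mutual information. Besides the chain rule, we use three standard facts.
\begin{enumerate}
\item[(E1)] (Pinsker) The square of the total variation distance is at most the relative entropy.
\item[(E2)] (Shearer) Let $\zeta_1,\dots,\zeta_L$ be independent, and let $S$ be a random subset of $[L]$ containing each index with probability $p$. Then $\EE_S\,\MI(\zeta_S;Y)\le p\,\MI(\zeta_{[L]};Y)$ for any $Y$.
\item[(E3)] (Fano) Two distributions on $\{0,1\}^s$ at total variation distance at most $\eta$ have entropies differing by at most $s\eta+2\sqrt\eta$.
\end{enumerate}
For (E2), note that $\MI(\zeta_S;Y)\le\sum_{i\in S}\MI(\zeta_i;Y,\zeta_{[i-1]})$, with equality when $S=[L]$.

\section{Pinning and transfer lemmas}\label{sec:transfer}

Fix $m\ge k$. An \emph{array} on a vertex set $V\supseteq[2m]$ is a pair $(X^*,Y^*)$ of families of random variables, indexed by the subsets of $V$ of size at most $k$, including $\emptyset$. We require that the $X^*_A$ are independent, that $Y^*_A\in\{0,1\}^{b_{|A|}}$ for some integers $b_0,\dots,b_k\ge0$, and that the joint law is invariant under permutations of $V$. For $0\le j\le k$ put
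\begin{align*}
h_j&:=\Ent\bigl(Y^*_{[j]}\bigm|X^*[j],\ (Y^*_A:A\subsetneq[j])\bigr),\\
\iota_j&:=h_j-\Ent\bigl(Y^*_{[j]}\bigm|X^*[m],\ (Y^*_A:A\subseteq[m],\ |A|\le j,\ A\ne[j])\bigr).
\end{align*}
So $\iota_j$ measures the irregularity at level $j$. Given $K\ge1$ and $0<\gamma\le1$, define
\begin{equation}\label{eq:pot}
\theta:=\frac{\gamma}{8m^kK},\qquad\lambda_j:=\theta^{2^{k-j}-1},\qquad\Phi:=\sum_{j=0}^k\lambda_j(h_j+b_j).
\end{equation}
Note that $\lambda_k=1$ and $\lambda_{j-1}=\theta\lambda_j^2\le\lambda_j/2$.

To \emph{pin at level} $j\ge1$, choose a set $Z\subseteq V\setminus[m]$ of $m-j$ vertices and form a new array on $V\setminus Z$. Replace $X^*_A$ by $(X^*_{A\cup S}:S\subseteq Z,\ |A\cup S|\le k)$. If $|A|<j$, replace $Y^*_A$ by $(Y^*_{A\cup S}:S\subseteq Z,\ |A\cup S|\le j)$. Keep the other $Y^*_A$.

\begin{lemma}[Pinning lemma]\label{lem:pin}
If $\Phi\le K$ and $\iota_j>\gamma$, then pinning at level $j$ decreases $\Phi$ by at least $\lambda_j\gamma/2$.
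\end{lemma}

\begin{proof}
Use primes for the new array. The entropy $h'_j$ is conditioned on $X^*[[j]\cup Z]$ and on all $Y^*_A$ with $A\subseteq[j]\cup Z$, $|A|\le j$ and $A\neq[j]$. By invariance, $h'_j=h_j-\iota_j$. For $i>j$ the label is unchanged and the conditioning is finer, so $h_i'\le h_i$. For $i<j$ we have $h'_i-h_i\le b'_i-b_i$, and
\[
b_i'-b_i\le m^k\max_{l>i}b_l\le m^kK/\lambda_{i+1},
\]
since $\lambda_lb_l\le K$. Therefore
\[
\Phi'-\Phi\le-\lambda_j\iota_j+2m^kK\theta\sum_{i<j}\lambda_{i+1}\le-\lambda_j\gamma+4m^kK\theta\lambda_j=-\lambda_j\gamma/2.\qedhere
\]
\end{proof}

The next lemma is a finite Aldous--Hoover theorem relative to the given variables $X$. For $b\ge1$ and $0<\e\le1$ put
\[
N(m,b,\e):=\bigl(64m^{2k}b/\e^2\bigr)^{2^k+1}.
\]

\begin{lemma}[Rounding lemma]\label{lem:round}
Let $n\ge N(m,b,\e)$. Let $Y=(Y_A)_{A\in r([n],k)}$ be random, with $Y_A\in\Sigma_{|A|}$ and $|\Sigma_j|\le2^b$. Suppose that the law of $(X[n],Y)$ is invariant under permutations of $[n]$. Then there are a random variable $\omega$ and, for each of its values, a randomized labeling $\psi^\omega$ with label sets $\Sigma_j$, such that
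\begin{enumerate}
\item[(a)] $\EE_\omega\TV\bigl(\law(X[m],Y[m]\mid\omega),\ \law(X[m],\psi^\omega[m])\bigr)\le\e$, where the second law is computed with $\omega$ held fixed and $X,\xi$ sampled afresh;
\item[(b)] if the restrictions of $Y$ to disjoint vertex sets are independent, then also
\[
\EE_\omega\TV\bigl(\law(Y[m]\mid\omega),\law(Y[m])\bigr)\le\e.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\gamma=\e^2/(2m^k)$ and $K=4b$ in \eqref{eq:pot}, and put $B=\theta^{-2^k}$. Then $n\ge B/\theta$. Encode the labels as $b$-bit strings and start from the array $(X[n],Y)$, with constant entries at $\emptyset$. It has $\Phi\le K$.

Pin the largest remaining vertices as long as some $\iota_j$ with $j\ge1$ exceeds $\gamma$. By Lemma~\ref{lem:pin} there are at most $2K/(\gamma\lambda_1)$ steps. So the set $Z$ of all pinned vertices has size at most $B$, and $V=[n]\setminus Z$ has size at least $n/2$. The final array $(X^*,Y^*)$ has $\iota_j\le\gamma$ for $j\ge1$, and $b_j\le K/\lambda_0\le B$ for all $j$. Put
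\[
\omega:=(X^*_\emptyset,Y^*_\emptyset)=(X[Z],Y^*_\emptyset).
\]

(a) Let $\kappa_j$ be the conditional law of $Y^*_{[j]}$ given $X^*[j]$ and $(Y^*_A:A\subsetneq[j])$. By invariance we may average it over the permutations of $[j]$, so we take it to be symmetric. Given $\omega$, generate a model of $(X^*,Y^*)[m]$ as follows. For $j=1,\dots,k$ in turn, first sample the $X^*_A$ with $|A|=j$ independently of the past, and then sample the $Y^*_A$ with $|A|=j$ one at a time from $\kappa_j$.

The variable $X^*_A$ consists of $X_A$ and finitely many other uniform variables. These others, and the randomness used to sample from $\kappa_j$, can be encoded in $\xi_A$. Reading off the coordinate $Y_A$ of $Y^*_A$ thus defines a randomized labeling $\psi^\omega$. (Replace any string that encodes no label by a fixed label.)

We bound the relative entropy of the true law with respect to the model, averaged over $\omega$, by the chain rule. Each $Y^*_A$ contributes at most $\iota_{|A|}\le\gamma$. The block $(X^*_A:A\in\binom{[m]}j)$ contributes at most its mutual information with
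\[
R:=\bigl((X^*_A,Y^*_A):A\subseteq V,\ |A|<j\bigr).
\]
By invariance, this mutual information is unchanged if $[m]$ is replaced by any $m$-subset of $V$. The family $(X^*_A:A\in\binom Vj)$ is independent of the $X^*$-part of $R$, so its mutual information with $R$ is at most the number of bits in the $Y^*$-part. By (E2), the block contributes at most
\[
\binom mj\binom{|V|}j^{-1}\cdot jB\binom{|V|}{j-1}\le\binom mj\frac{4k^2B}{n}\le\binom mj\gamma.
\]
The total is at most $2m^k\gamma=\e^2$, and (a) follows from (E1) and Jensen's inequality.

(b) Take $L=\lfloor n/(4m)\rfloor$ disjoint $m$-sets $M_1,\dots,M_L$ in $V$, and let $Y^\circ=(Y[M_1],\dots,Y[M_L])$. By invariance and (E2),
\[
L\cdot\MI(Y[m];\omega)\le\MI(Y^\circ;\omega)\le B+\MI(Y^\circ;X[Z]).
\]
Outside the $M_i$ there are at least $n/(2B)$ disjoint sets of size $|Z|$ in $[n]$. The restrictions of $X$ to them are independent, and by the invariance of $(X[n],Y)$ each has the same joint law with $Y^\circ$ as $X[Z]$ does. By (E2) again,
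\[
\MI(Y^\circ;X[Z])\le\frac{2B}{n}\Ent(Y^\circ)\le\frac{2BLm^kb}{n}.
\]
Hence $\MI(Y[m];\omega)\le(8m+2m^kb)B/n\le\e^2$, and (E1) gives (b).
\end{proof}

\begin{theorem}[Transfer]\label{thm:transfer}
Let $\phi$ and $\phi'$ be labelings with the same label sets. Let $\psi$ be a labeling such that $(\phi,\psi)$ has $b$ bits, and let $n\ge N(m,b,\e)$. Then there is a labeling $\psi'$, with the same label sets as $\psi$, such that
\[
\tau_m\bigl((\phi,\psi),(\phi',\psi')\bigr)\le\tau_n(\phi,\phi')+3\e.
\]
\end{theorem}

\begin{proof}
Couple two copies $X[n]$ and $X'[n]$ so that $\phi[n]$, computed from $X$, differs from $\phi'[n]$, computed from $X'$, with probability $\tau_n(\phi,\phi')$. Applying one uniformly random permutation to both copies makes the coupling invariant.

Apply Lemma~\ref{lem:round} to $X'$ and $Y=(\phi,\psi)[n]$, the latter computed from $X$. Let $\chi^\omega$ be the second component of $\psi^\omega$. Consider the four laws
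\[
\law\bigl((\phi',\chi^\omega)[m]\bigr),\quad\law\bigl((\phi',\psi)[m]\mid\omega\bigr),\quad\law\bigl((\phi,\psi)[m]\mid\omega\bigr),\quad\law\bigl((\phi,\psi)[m]\bigr).
\]
On average over $\omega$, the consecutive distances are at most $\e$, $\tau_n(\phi,\phi')$ and $\e$, by (a), the coupling and (b) respectively. Fix a value of $\omega$ for which their sum is at most its mean, and apply Lemma~\ref{lem:derand}.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Let $0<\e\le1$. If $b\ge1/\e$ then $\rho_b/b\le\e$. If $b<1/\e$, apply Theorem~\ref{thm:transfer} with $m=k$ to the two hypergraphons and a partition into $2^b$ parts. This gives $\rho_b\le\tau_n+3\e$ for some $n=O(\e^{-3(2^k+1)})$. Hence
\[
\delta\le3\e+O\bigl(\e^{-3(2^k+1)}d\bigr).
\]
Take $\e=d^{2^{-k-2}}$, or let $\e\to0$ if $d=0$. Since $2^{k+2}-3(2^k+1)\ge1$, we get $\delta=O(\e)$.
\end{proof}

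\section{Decoding and counting lemmas}\label{sec:count}

A \emph{$W$-labeling} is a labeling whose level $k$ is the edge indicator of $W$. A quotient colors only the $(k-1)$-sets, and we first show that this suffices to control labels at all levels.

\begin{lemma}[Decoding lemma]\label{lem:decode}
Let $0<\eta<1$, and suppose that $\rho_b(U,W)\le\eta$ for some $b\ge2^k(B+1+\log(1/\eta))$. Then for every $U$-labeling $\phi$ with $B$ bits there is a $W$-labeling $\phi'$, with the same label sets, such that $\tau_k(\phi,\phi')=O(\eta)$.
\end{lemma}

\begin{proof}
Give each vertex $v$ an independent uniform \emph{tag} $\sigma(v)\in[\lceil1/\eta\rceil]$. If the tags on a $(k-1)$-set $f$ are distinct, color $f$ by the set $\sigma(f)$ together with the function $\sigma(A)\mapsto\phi_A$, $A\in r(f)$. Otherwise give $f$ a dummy color. This rule is symmetric and uses at most $2^b$ colors.

Call a coloring of the faces of a $k$-set $e$ \emph{coherent} if it arises by this rule from some distinct tags $(\sigma^e(v))_{v\in e}$ and some labels $(\phi^e_A)_{A\in r_<(e)}$. These data are then unique, because $\sigma^e(v)$ is the only tag that occurs on the faces of $e$ but not on $e\setminus\{v\}$. For incoherent $e$, give $\phi^e_A$ a default value.

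By Lemma~\ref{lem:derand} and the hypothesis, there is a partition $\cQ$ with the following properties. Under $(W,\cQ)$, a given $k$-set is coherent with probability $1-O(\eta)$. Moreover, the joint law of $\phi^{[k]}$ and the edge indicator of $[k]$ is within $O(\eta)$ of the law of $\phi[k]$.

\medskip\noindent\emph{Claim.} If all $k$-subsets of a $2k$-set $M$ are coherent, then $\phi^e_A$ is the same for all $k$-sets $e$ with $A\subsetneq e\subseteq M$.

\smallskip\noindent\emph{Proof of Claim.} Write $\sigma(f)$ for the set of tags in the color of $f$. Let $f\subseteq M$ be a $(k-1)$-set, let $v\in f$, and put $g=f\setminus\{v\}$. The $k+2$ sets $\sigma(g\cup\{u\})$, $u\in M\setminus g$, have size $k-1$, and any two share exactly $k-2$ elements. Such a family either has $k-2$ elements in common or lies inside one $k$-set. The latter allows only $k$ members, so there is a common core of size $k-2$.

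For every $k$-set $e$ with $f\subset e\subseteq M$, this core is $\sigma^e(g)$, so $\sigma^e(v)$ is the unique element of $\sigma(f)$ outside it. Hence $\sigma^e$ restricted to $f$ does not depend on $e$, and neither does $\phi^e_A$ for $A\subseteq f$. Finally, any two $k$-subsets of $M$ containing $A$ are joined by a chain of such sets in which neighbors share $k-1$ vertices. $\square$

\medskip
Let $Z=\{k+1,\dots,2k\}$. For $A$ disjoint from $Z$ with $1\le|A|<k$, put $\phi'_A:=\phi^e_A$, where $e$ consists of $A$ and the first $k-|A|$ elements of $Z$. For each value of $X[Z]$ this is a randomized labeling, the extra randomness being the $X_{A\cup S}$ with $\emptyset\ne S\subseteq Z$. By the Claim, some value of $X[Z]$ makes $\phi'_A=\phi_A^{[k]}$ for all $A\in r_<[k]$ with conditional probability $1-O(\eta)$. Fixing $X[Z]$ does not change the law of $(W,\cQ)[k]$. Add the edge indicator of $W$ at level $k$ and apply Lemma~\ref{lem:derand}.
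\end{proof}

\begin{lemma}[Counting lemma]\label{lem:count}
There is $c=c(k)>0$ with the following property. Let $m\ge k$, $0<\e\le1$ and $B=(512m^{3k}/\e^2)^{2^{k-1}}$. If $\delta(U,W)\le cB^{-3}$, then $\tau_m(U,W)\le\e$.
\end{lemma}

\begin{proof}
Take $\gamma=\e^2/(16m^{2k})$ and $K=4$ in \eqref{eq:pot}, so that $B=1/(\theta\lambda_1)$. Consider $W$-labelings $\phi$ with label sets $\{0,1\}^{b_j}$, where $b_k=1$. Such a labeling is an array with $Y^*_A=\phi_A$, with $b_0=0$, and with constant $X^*$. Its potential $\Phi(\phi)$ depends only on the $b_j$ and the law of $\phi[k]$, and is continuous in that law. Let $\Phi(W)$ be the infimum of $\Phi(\phi)$. Taking $b_j=0$ for $j<k$ shows that $\Phi(W)\le2$. Any $\phi$ with $\Phi(\phi)\le4$ has $B$ bits.

\medskip\noindent\emph{Claim.} If $\Phi(\phi)<\Phi(W)+1/B$, then $\iota_j\le\gamma$ for $1\le j\le k$.

\smallskip\noindent\emph{Proof of Claim.} Otherwise, pinning a set $Z$ lowers the potential by at least $\lambda_1\gamma/2\ge1/B$. The new entry $Y^*_\emptyset$ is a function of $X[Z]$. For each value of $X[Z]$, the other entries form a randomized labeling whose level $k$ is the edge indicator of $W$. Conditioning does not increase entropy, so for some value its potential is less than $\Phi(W)$. By Lemma~\ref{lem:derand} the same holds for some $W$-labeling, a contradiction. $\square$

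\medskip
Let $\eta=c_1B^{-2}$ with $c_1=c_1(k)$ small. The value of $b$ needed in Lemma~\ref{lem:decode} is $O(B)$, so $\rho_b\le b\delta\le\eta$ if $c$ is small. Thus every $U$-labeling $\phi$ with $\Phi(\phi)\le4$ is matched by a $W$-labeling $\phi'$ with $\tau_k(\phi,\phi')=O(\eta)$. By (E3) and the choice of $c_1$,
\[
\tau_k(\phi,\phi')\le\sqrt\gamma\qquad\text{and}\qquad|\Phi(\phi)-\Phi(\phi')|\le\frac1{4B}.
\]
The same holds with $U$ and $W$ exchanged, so $|\Phi(U)-\Phi(W)|\le1/(4B)$. Choose $\phi$ with $\Phi(\phi)<\Phi(U)+1/(4B)$. Then the Claim applies to both $\phi$ and $\phi'$.

Let $\kappa_j$ be the conditional law of $\phi_{[j]}$ given $(\phi_A:A\in r_<[j])$, and define $\kappa'_j$ likewise for $\phi'$. Averaged over the labels of $\phi$, the total variation distance between $\kappa_j$ and $\kappa_j'$ is at most $2\tau_k(\phi,\phi')\le2\sqrt\gamma$. Let $\mu$ be the law obtained by labeling the members of $r([m],k)$ in order of increasing size, using the $\kappa'_j$.

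Reveal $\phi[m]$ in the same order. By the Claim and (E1), the conditional law of each label given the past is on average within $\sqrt\gamma$ of $\kappa_j$, and hence within $3\sqrt\gamma$ of $\kappa'_j$. Coupling one label at a time gives $\TV(\law(\phi[m]),\mu)\le3m^k\sqrt\gamma$. Similarly $\TV(\law(\phi'[m]),\mu)\le m^k\sqrt\gamma$. So $\tau_m(U,W)\le\tau_m(\phi,\phi')\le4m^k\sqrt\gamma=\e$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
We may assume that $d=d(U,W)>0$, and we always have $d\le1/k$. Put $\e=d/2$ and $m=\lceil1/\e\rceil$. If $\tau_m\le\e$, then $\tau_n/n\le\e$ for all $n$, which is false. So Lemma~\ref{lem:count} gives $\delta>cB^{-3}$. Since $m^{3k}/\e^2=O(\e^{-4k})$, we have $B^3=O(d^{-6k2^k})$.
\end{proof}

\section{Branching partitions}\label{sec:branch}

\subsection{Regular partitions transfer}
For $D\colon[0,1]^{r_<[k]}\to\mathbb R$, let
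\[
\norm D_\square:=\sup_{u_1,\dots,u_k}\Bigl|\int D(x)\prod_{i=1}^ku_i(x_{r([k]\setminus\{i\})})\,dx\Bigr|,
\]
where the $u_i$ take values in $[0,1]$. The norm $\norm\cdot_{\square^{k-1}}$ of \cite{Z15} allows only symmetric $u_i$, so it is no larger. Let $W_\cQ$ be obtained by averaging $W$ over each cell, a \emph{cell} being a set on which the colors of all $k$ faces are fixed.

\begin{lemma}\label{lem:oct}
Let $\tau=\tau_{2k}((W,\cQ),(W',\cQ'))$. Then
\[
\norm{W'-W'_{\cQ'}}_\square=O\bigl((\norm{W-W_\cQ}_\square+\tau)^{2^{-k}}\bigr).
\]
\end{lemma}

\begin{proof}
Let $F$ be the complete $k$-partite $k$-uniform hypergraph with parts of size two. For symmetric $D$ with $|D|\le1$, put $t(F,D)=\EE\prod_{e\in F}D(X_{r_<(e)})$. We use the standard inequalities (see \cite{KM15})
\[
\norm D_\square^{2^k}\le t(F,D)\le2^k\norm D_\square.
\]
The first follows from $k$ applications of Cauchy--Schwarz. For the second, fix all variables except those of one edge, group the other factors into $k$ functions of its faces, and split these into positive and negative parts.

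Let $w$ be the table of averages of $W$ on the cells of $\cQ$. Let $W^\circ$ take the same values on the corresponding cells of $\cQ'$. Both $t(F,W-W_\cQ)$ and $t(F,W'-W^\circ)$ are expectations of the same function
\[
\prod_{e\in F}\bigl(1_{e\text{ is an edge}}-w(\text{colors of the faces of }e)\bigr)
\]
of the labeled sample, so they differ by at most $2\tau$. Comparing quotients gives $\norm{W^\circ-W'_{\cQ'}}_1\le4\tau$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
The weak regularity lemma \cite{FK99} (see \cite[Lem.~2.2]{Z15}) gives a partition $\cQ$ of $[0,1]$ into at most $2^{2/\e^2}$ parts with $\norm{U-U_\cQ}_\square\le\e$. Since $N(4,O(\e^{-2}),\e)=O(\e^{-20})$, for large $n$ we may apply Theorem~\ref{thm:transfer} with $m=4$ and $\e=O(n^{-1/20})$. It gives $\cQ'$ with
\[
\tau:=\tau_4((U,\cQ),(W,\cQ'))\le\tau_n(U,W)+3\e.
\]
By Lemma~\ref{lem:oct}, $\norm{W-W_{\cQ'}}_\square=O((\e+\tau)^{1/4})$. Overlaying corresponding parts shows that $\delta_\square(U_\cQ,W_{\cQ'})=O(\tau)$. This proves the first statement. Under the hypothesis of the second, inclusion--exclusion gives $\tau_n\le3^{\binom n2}2^{-n^2}\le2^{-n^2/5}$.
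\end{proof}

\subsection{Partitionable convergence}
We recall the definitions from \cite[\S6]{Z15}, where $k=1$ is allowed. A \emph{branching partition} $\sP$ of $[0,1]^{r[k]}$ of \emph{degree} $(p_1,p_2,\dots)$ is a sequence of symmetric partitions $\cP_0,\cP_1,\dots$. Here $\cP_0$ is trivial, and $\cP_l$ splits each part of $\cP_{l-1}$ into $p_l$ ordered, possibly empty, parts. The parts $P_i$ of level $l$ are indexed by $i\in[p_1]\times\dots\times[p_l]$. A part $P$ defines a hypergraphon $W^P:=\int_0^11_P\,dx_{[k]}$.

Let $\sP_1,\sP_2,\dots$ and $\wt\sP$ have the same degree. The sequence \emph{left-converges} to $\wt\sP$ if at each level the densities of all edge-colored hypergraphs converge. Equivalently, $\tau_m(\cP_{n,l},\wt\cP_l)\to0$ for all $l$ and $m$.

\emph{Partitionable convergence}, written $\sP_n\dashto\wt\sP$, is defined recursively. For $k=1$ it means that the measure of each $P_{n,i}$ tends to that of $\wt P_i$. For $k\ge2$ it means that there are branching partitions $\sQ_n$ and $\wt\sQ$ of $[0,1]^{r[k-1]}$, all of the same degree, such that
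\begin{enumerate}
\item[(a)] $\norm{W^P-(W^P)_{\cQ_{n,s}}}_{\square^{k-1}}\le1/s$ for all $n$, $s$ and all parts $P$ of $\sP_n$ of level at most $s$;
\item[(b)] $\sQ_n\dashto\wt\sQ$;
\item[(c)] $W^{P_{n,i}}/\cQ_{n,s}\to W^{\wt P_i}/\wt\cQ_s$ as $n\to\infty$, for all $i$ and $s$;
\item[(d)] $(W^{\wt P})_{\wt\cQ_s}\to W^{\wt P}$ almost everywhere as $s\to\infty$, for every part $\wt P$ of $\wt\sP$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:conj}]
Partitionable convergence implies left-convergence by \cite[Lem.~6.7]{Z15}. We prove the converse by induction on $k$. It is trivial for $k=1$, so let $k\ge2$. Let $c=c(k)>0$ be small.

Let $\cD_N$ be the partition of $[0,1]^{r[k-1]}$ into orbits, under permutations of $[k-1]$, of dyadic boxes of side $2^{-N}$. Suppose that $x_1,\dots,x_k$ lie in distinct dyadic intervals of this length. These intervals then act as the tags in Lemma~\ref{lem:decode}, so the cell of $x\in[0,1]^{r_<[k]}$ is the dyadic box containing $x$. By martingale convergence, $W_{\cD_N}\to W$ almost everywhere and in $L^1$, for every $W$.

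Choose $N_1<N_2<\cdots$ so that $\wt\cQ_s:=\cD_{N_s}$ satisfies
\begin{equation}\label{eq:L1}
\norm{W^{\wt P}-(W^{\wt P})_{\wt\cQ_s}}_1\le cs^{-2^k}
\end{equation}
for all parts $\wt P$ of level at most $s$. Let $M_s$ be the number of such parts. By adding empty parts, make $\wt\sQ$ a branching partition of some degree $(q_1,q_2,\dots)$ with $q_s\ge2^{kM_ss^2}$. Then (d) holds.

By left-convergence and Theorem~\ref{thm:transfer}, there are $n_1<n_2<\cdots$ such that for all $n\ge n_s$ some partition $\cQ$, indexed like $\wt\cQ_s$, satisfies
\begin{equation}\label{eq:lift}
\tau_{2k+s}\bigl((\wt\cP_s,\wt\cQ_s),(\cP_{n,s},\cQ)\bigr)\le cs^{-2^k}.
\end{equation}
Let $s(n)$ be the largest $s$ with $n_s\le n$, or $0$ if there is none. Take the partition in \eqref{eq:lift} for $s=s(n)$ as $\cQ_{n,s(n)}$, and define the earlier levels of $\sQ_n$ by merging parts according to their indices.

Merging parts does not increase $\tau$. Also, for any part $P$ and any $\cQ$, the labelings $(1_P,\cQ)$ and $(W^P,\cQ)$ have samples with the same law. So \eqref{eq:L1}, \eqref{eq:lift} and Lemma~\ref{lem:oct} give (a) for $s\le s(n)$, provided that $c$ is small.

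Build the levels $s>s(n)$ successively with the weak regularity lemma \cite[Lem.~5.2]{Z15}. It states that, given $M$ hypergraphons, the parts of any symmetric partition can each be split into $\lceil2^{kMs^2}\rceil$ parts so that each of these hypergraphons is within $1/s$ of its cell average in $\norm\cdot_{\square^{k-1}}$. After padding with empty parts, $\sQ_n$ has the required degree and (a) holds for all $s$.

Since $s(n)\to\infty$, \eqref{eq:lift} gives (c). It also shows that $\sQ_n$ left-converges to $\wt\sQ$, so (b) follows from the induction hypothesis.
\end{proof}

\section{Sampling}\label{sec:sample}

Fix $m\ge k$ and label sets of size at most $2^b$. A \emph{test} is a function $T$, with values in $[0,1]$, of a hypergraph on $[m]$ together with an assignment of labels to $r([m],k)$. Put $\val_T(W):=\sup_\psi\EE\,T((W,\psi)[m])$, where $\psi$ ranges over labelings.

For a finite hypergraph $H$, let $v(H)$ be the maximum, over all assignments of labels to $r(V(H),k)$, of the average of $T$ over $m$-tuples of distinct vertices. Then
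\begin{equation}\label{eq:finite}
|v(H)-\val_T(W^H)|\le m^2/|V(H)|.
\end{equation}
Indeed, an assignment defines a labeling that is constant on products of the intervals of $W^H$. Conversely, a labeling gives a random assignment, by choosing each $x_v$ uniformly in the interval of $v$ and the other coordinates uniformly in $[0,1]$. In both directions the only error comes from two of the $m$ vertices falling in the same interval.

\begin{lemma}[Sampling lemma]\label{lem:sample}
If $n\ge N(m,b,\e)$, then
\[
\PP\bigl(|\val_T(\GG(n,W))-\val_T(W)|>3\e\bigr)\le2\exp(-2\e^2n/m^2).
\]
\end{lemma}

\begin{proof}
Let $H=\GG(n,W)$. Restricting labelings to the sample shows that $\EE\,v(H)\ge\val_T(W)$. Let $Y$ be a uniformly random optimal assignment for $H$. The law of $(X[n],Y)$ is invariant, so Lemmas~\ref{lem:round}(a) and~\ref{lem:derand} give $\EE\,v(H)\le\val_T(W)+\e$.

Group the variables $X_A$ according to $\max A$. Changing one group affects only edges through one vertex, so it changes $v(H)$ by at most $m/n$. Now apply McDiarmid's inequality and \eqref{eq:finite}.
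\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sample}]
Let $\alpha=\alpha(k)>0$ be small, let $\e=n^{-\alpha}$, and let $q=2^b\le n^\alpha$. Put $L=\lceil q^k/\e^2\rceil$ and $m=kL$. For a distribution $\mu$ on $[q]^k\times\{0,1\}$, let $T_\mu$ be one minus the total variation distance from $\mu$ to the empirical distribution of face colors and edge indicators over $L$ disjoint $k$-sets.

The empirical distribution is within $\e$ of the quotient in expectation. So for every $U$, the number $1-\val_{T_\mu}(U)$ is within $\e$ of the distance from $\mu$ to $\cS_b(U)$. Apply Lemma~\ref{lem:sample} to each $\mu$ in an $\e$-net, which we may take of size $\exp(O(n^{\alpha k}\log n))$. If $\alpha$ is small and $n$ is large, then $n\ge N(m,b,\e)$ and each failure probability is at most $\exp(-\sqrt n)$. So with probability $1-o(1)$ we have $\rho_b(W,\GG(n,W))=O(\e)$ for all $b\le\alpha\log n$. Larger $b$ contribute at most $1/(\alpha\log n)$ to $\delta$.

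For the lower bound, color each face by the multiset of intervals of $W^H$ containing its vertex coordinates. This uses at most $n^{k-1}$ colors, and the colors determine the edge indicator of $W^H$. In any quotient of the constant $1/2$, they predict it correctly with probability $1/2$. Hence $\rho_b\ge1/2$ for $b=\lceil(k-1)\log n\rceil$.
\end{proof}

\begin{corollary}\label{cor:test}
Let $\Pi$ be a property of $k$-uniform hypergraphs. Suppose that a tester, looking at $m$ random vertices, accepts members of $\Pi$ and rejects hypergraphs at normalized edit distance more than $\e$ from $\Pi$, each with probability at least $1-\e$. Then the distance to $\Pi$ can be estimated within $O(\e)$, with probability $2/3$, from $(m/\e)^{O(1)}$ vertices.
\end{corollary}

\begin{proof}
If the input $H$ has fewer than $m^2/\e$ vertices, read all of it. Otherwise let one-bit labels on $k$-sets describe a second hypergraph $H'$. Let $T$ be the probability that the tester accepts the sample of $H'$, times the indicator that $H$ and $H'$ agree on $[k]$. Then $1-v(H)$ is within $\e$ of the distance from $H$ to $\Pi$. Apply \eqref{eq:finite} and Lemma~\ref{lem:sample} with $W=W^H$.
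\end{proof}

\section{The exponent}\label{sec:sharp}

Let $k\ge3$. For every large $\ell$ we construct $U$ and $W$ with
\begin{equation}\label{eq:goal}
d(U,W)\le\ell^{-2^{k-3}}\qquad\text{and}\qquad\delta(U,W)=\Omega(1/\ell),
\end{equation}
which proves Theorem~\ref{thm:sharp}. The idea is that $O(\ell)$-bit labels on $(k-1)$-sets can commit each vertex to a string of length $\ell^{2^{k-2}}$.

\subsection{The construction}
By the Gilbert--Varshamov bound there is a linear code $\cC\subseteq\mathbb F_2^{4\ell}$ of dimension $\ell$ and relative distance at least $1/10$. We may assume that a codeword is determined by its first $\ell$ entries.

Let $J=\{0,1\}^{k-2}$. A \emph{point} is an element of $[4\ell]^J$, and it is \emph{active} if it lies in $[\ell]^J$. A \emph{tensor codeword} is a function $P\colon[4\ell]^J\to\mathbb F_2$ whose restriction to every axis-parallel line is in $\cC$. The values of a uniformly random tensor codeword at the active points are independent uniform bits.

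In $U$, the variable $X_v$ encodes a uniform point $z_v$ and an independent uniform tensor codeword $P_v$. A $k$-set $e$ is an edge when
\begin{equation}\label{eq:edge}
\sum_{\substack{x,y\in e,\ x\ne y\\ z_y\text{ active}}}P_x(z_y)=1\quad\text{in }\mathbb F_2.
\end{equation}
In $W$, the variable $X_v$ encodes a uniform point and $X_{\{x,y\}}$ encodes a uniform bit. A $k$-set is an edge when the bits of those of its pairs that have an active point sum to $1$.

Given that the points of the $n$ vertices are distinct, the two samples have the same law. So $\tau_n\le\min(1,n^2\ell^{-|J|})$, which gives the first part of \eqref{eq:goal}.

\subsection{A labeling of $U$}
A \emph{node} of depth $j$ is the set $I\subseteq J$ of strings with a given prefix of length $j$. If $j<k-2$, it is the union of two children $I_0$ and $I_1$. Otherwise it is a \emph{leaf}.

Let $I$ have depth $j$, let $A=(x,y_1,\dots,y_j)$ be a tuple of vertices, and let $y$ be a vertex. Repetitions are allowed. Define a point $\zeta$ by taking its coordinates in $I$ from $z_y$, and every other coordinate from $z_{y_i}$, where $i$ is the first position at which that coordinate departs from the prefix of $I$. Put $g_I(A;y):=P_x(\zeta)$. Then $g_J(x;y)=P_x(z_y)$, and if $I$ is not a leaf,
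\begin{align}
g_I(A;y)&=g_{I_1}(Ay;y),\label{eq:down}\\
g_{I_1}(Ay;u)&=g_{I_0}(Au;y).\label{eq:swap}
\end{align}
Each instance of \eqref{eq:swap} involves at most $k$ vertices. If $I$ is a leaf, then $A$ has $k-1$ entries, and $g_I(A;y)$ is one entry of a codeword $\beta_I(A)\in\cC$. The entry is selected by the $I$-coordinate of $z_y$.

Let $\phi$ be the following $U$-labeling. Each vertex records its point. In addition, each set $S$ of at most $k-1$ vertices with distinct points records a table. The table lists $\beta_I(A)$ for every leaf $I$ and every tuple $A$ with underlying set $S$, indexed by $I$ and the tuple of points of $A$. This labeling is symmetric and has $O(\ell)$ bits.

\subsection{The labeling does not transfer}
Let $\eta=\eta(k)>0$ be small and let $\ell\ge1/\eta$. Suppose that $\rho_b(U,W)\le\eta$, where $b=O(\ell)$ is as in Lemma~\ref{lem:decode}. We derive a contradiction, which proves the second part of \eqref{eq:goal}.

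The lemma gives a $W$-labeling $\phi'$ with $\tau_k(\phi,\phi')=O(\eta)$. From now on $z_v$ is the point recorded by $\phi'$. After changing the vertex labels on a set of measure $O(\eta)$, it is exactly uniform. Read $\beta_I(A)\in\cC$ from the tables of $\phi'$, using the zero codeword for a missing entry. This defines $g_I$ at the leaves, and \eqref{eq:down} defines it at the other nodes.

Write $\approx$ for equality with probability $1-O(\eta)$. We consider finitely many vertices whose variables $X_v$ may be coupled with each other. The $X_S$ with $|S|\ge2$ remain independent of everything else. A tuple is \emph{standard} if the $X_v$ of its distinct entries are independent and uniform. A \emph{fresh} vertex is a new one whose variable is uniform and independent of those under consideration.

Since $\tau_k(\phi,\phi')=O(\eta)$, the identity \eqref{eq:swap} holds with $\approx$ for every standard $(A,y,u)$. Likewise, the edge indicator of $[k]$ in $W$ is $\approx$ the sum in \eqref{eq:edge} with $g_J(x;y)$ in place of $P_x(z_y)$.

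\medskip\noindent\emph{Claim.} Let $(A,y)$ and $(A',y')$ be standard, with $z_y$ and $z_{y'}$ agreeing on $I$. If $g_I(A;u)\approx g_I(A';u)$ for a fresh $u$, then $g_I(A;y)\approx g_I(A';y')$.

\smallskip\noindent\emph{Proof of Claim.} For a leaf, the hypothesis and the distance of $\cC$ give $\beta_I(A)\approx\beta_I(A')$, and the conclusion follows. Now assume the Claim for $I_0$ and $I_1$.

Let $w$ and $u$ be fresh. Let $\wt w$ be a new vertex whose variable is uniform, conditioned on $z_{\wt w}$ agreeing with $z_w$ on $I_0$ and with $z_u$ elsewhere. Then $\wt w$ is fresh with respect to $A$ and $A'$. For a fresh $u'$, we have
\[
g_{I_1}(Aw;u')\approx g_{I_0}(Au';w)\approx g_{I_0}(Au';\wt w)\approx g_{I_1}(A\wt w;u').
\]
The outer steps are \eqref{eq:swap}. The middle step is the Claim for $I_0$, whose hypothesis is trivial here. The Claim for $I_1$ now gives
\[
g_{I_1}(Aw;u)\approx g_{I_1}(A\wt w;\wt w)=g_I(A;\wt w).
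\]
The same holds for $A'$, and $g_I(A;\wt w)\approx g_I(A';\wt w)$ by hypothesis. Hence $g_{I_1}(Aw;u)\approx g_{I_1}(A'w;u)$.

By \eqref{eq:swap}, $g_{I_0}(Au;w)\approx g_{I_0}(A'u;w)$. The Claim for $I_0$ gives $g_{I_0}(Au;y)\approx g_{I_0}(A'u;y')$. By \eqref{eq:swap} again, $g_{I_1}(Ay;u)\approx g_{I_1}(A'y';u)$. Finally, the Claim for $I_1$ gives $g_{I_1}(Ay;y)\approx g_{I_1}(A'y';y')$, which is the conclusion by \eqref{eq:down}. $\square$

\medskip
Apply the Claim with $I=J$, $A=A'=(x)$, and a new vertex $y'$ with $X_{y'}=X_y$. The value $g_J(x;y)$ is a function of $X_x$, $X_y$ and $X_{\{x,y\}}$. So resampling $X_{\{x,y\}}$ changes it with probability $O(\eta)$. Consequently, resampling all $X_S$ with $|S|\ge2$ changes the edge indicator of $[k]$ with probability $O(\eta)$. By the definition of $W$, this probability is at least $\frac12\cdot4^{-|J|}$. For small $\eta$ this is a contradiction, and Theorem~\ref{thm:sharp} is proved. \qed

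\medskip
We end with the exponent that we have not determined. Let $W\equiv1/2$ and let $H$ be a typical sample $\GG(n,W)$. Then $\delta(W,H)=O(1/\log n)$ by Theorem~\ref{thm:sample}. On the other hand, $\GG(m,W^H)$ takes at most $n^m$ values, so $\tau_m(W,H)\ge1/2$ for some $m=O((\log n)^{1/(k-1)})$. Thus an inequality $\delta=\Omega(d^a)$ requires $a\ge k-1$, while Theorem~\ref{thm:main} gives $a=6k2^k$.

\begin{question}\label{q}
Does $\delta=\Omega(d^a)$ hold with $a$ polynomial in $k$?
\end{question}

\end{document}
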